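\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Chowla's conjecture for binary forms with many quadratic factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Chowla's conjecture for every binary form which is a product of linear and quadratic forms and has a linear factor of odd multiplicity. The number of quadratic factors is arbitrary and the averages are unweighted. We deduce this from a generalized von Neumann theorem: a Gowers uniform function of a linear form does not correlate with any product of bounded functions of irreducible binary quadratic forms. The reason is that such a product has subexponentially many words along suitable sets of matrices of fixed determinant. We also show that the Liouville function of such a form is Gowers uniform on $\Z^2$, and that root numbers are equidistributed in new families of elliptic curves.
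\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda$ be the Liouville function, extended to $\Z$ by $\lambda(-n)=\lambda(n)$ and $\lambda(0)=0$. One form of the prime number theorem is
\[
\lim_{N\to\infty}\E_{n\le N}\lambda(n)=0.
\]
(Our notation is collected in Subsection \ref{background}.) In the same way, the prime number theorem for the Hecke characters of a quadratic field gives
\[
\lim_{N\to\infty}\E_{m,n\le N}\lambda(Q(m,n))=0
\]
for every irreducible binary quadratic form $Q$. Chowla \cite{Cho} predicted such cancellation along any polynomial which is not a constant times a square. The homogeneous version of his conjecture is the following.

\begin{conj}[Chowla's conjecture for binary forms]\label{chowla}
If $F\in\Z[m,n]$ is homogeneous and is not a constant multiple of a square, then
\[
\lim_{N\to\infty}\E_{m,n\le N}\lambda(F(m,n))=0.
\]
\end{conj}

Helfgott proved this for cubic forms \cite{Hel05,Hel06}. For products of linear forms it follows from the work of Green, Tao and Ziegler \cite{GT10,GT12,GTZ}. Frantzikinakis and Host \cite{FH17} allowed one positive definite quadratic factor of a special shape alongside the linear ones, and their method was extended to an arbitrary irreducible quadratic factor in \cite{Sun,FKM}. There are also results for random forms \cite{Diao}. For a fixed form, each of the results just listed permits at most one irreducible factor which is not linear. We permit any number of quadratic factors.

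\begin{thm}\label{liouville}
Let $F\in\Z[m,n]$ be a nonzero binary form whose irreducible factors over $\Q$ have degree at most $2$. Suppose that some linear factor of $F$ has odd multiplicity, as is always the case when $\deg F$ is odd. Then Conjecture \ref{chowla} holds for $F$. More generally,
\[
\sum_{\substack{z\in N\Omega\cap\Z^2\\ z\equiv z_0 \bmod M}}\lambda(F(z))=o(N^2)
\]
for every bounded convex set $\Omega\subset\R^2$, every $M\ge1$ and every $z_0\in\Z^2$. The same is true for the M\"obius function $\mu$.
\end{thm}

For example, for every $k$,
\[
\lim_{N\to\infty}\E_{m,n\le N}\,\lambda\big(n(m^2+n^2)(m^2+2n^2)\cdots(m^2+kn^2)\big)=0.
\]

The proof comes from the circle of ideas around word growth. Sarnak \cite{Sar} observed that Chowla's conjecture for the shifts $\lambda(n+h_1)\cdots\lambda(n+h_k)$ implies that $\lambda$ is orthogonal to every sequence with subexponentially many words. Building on Tao's logarithmic two-point theorem \cite{Tao16}, Frantzikinakis and Host \cite{FH18} proved this orthogonality on logarithmic average for linear word growth, and McNamara \cite{McN} proved it for subquadratic word growth. (The two-point theorem has since been obtained without logarithmic weights \cite{OAI}.) In two variables, Chowla's conjecture for linear forms is a theorem, so the whole subexponential range is available. Our main observation is that \emph{every} function of an irreducible quadratic form has subexponentially many words, provided that the words are read along the right set of matrices. In particular, multiplicativity plays no role for the quadratic factors.

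\begin{defn}
For a finitely supported $f\colon\Z^d\to\C$, let
\[
\|f\|_{U^s(N)}^{2^s}=N^{-d(s+1)}\sum_{x,h_1,\dots,h_s\in\Z^d}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega_1h_1+\dots+\omega_sh_s),
\]
where $\mathcal C$ is complex conjugation. A $1$-bounded function $f=f_N$ depending on $N$ is \emph{Gowers uniform} if it is supported in a ball of radius $O(N)$ about the origin and $\|f_N\|_{U^s(N)}\to0$ for every $s\ge1$.

Fix a nonzero linear form $L\in\Z[m,n]$. A form in $\Z[m,n]$ is \emph{admissible} if it is either an irreducible quadratic form or a linear form which is not a multiple of $L$.
\end{defn}

Our main results are the following two theorems.

\begin{thm}\label{mainthm}
Let $F_1,\dots,F_k$ be admissible and let $\Omega\subset\R^2$ be bounded and convex. Let $f\colon\Z\to\C$ be Gowers uniform, and let $b_1,\dots,b_k\colon\Z\to\C$ be any $1$-bounded functions, which may depend on $N$. Then
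\[
\sum_{z\in N\Omega\cap\Z^2}f(L(z))\prod_{i\le k}b_i(F_i(z))=o(N^2).
\]
\end{thm}

\begin{thm}\label{uniformthm}
Under the same hypotheses, the function
\[
z\mapsto 1_{N\Omega}(z)\,f(L(z))\prod_{i\le k}b_i(F_i(z))
\]
is Gowers uniform on $\Z^2$.
\end{thm}

When all the $F_i$ are linear, Theorem \ref{mainthm} is the usual generalized von Neumann theorem, in which each $b_i$ is removed by applying Cauchy--Schwarz along the level sets of $F_i$. A level set of an irreducible quadratic form contains only $N^{o(1)}$ of our points, and we argue quite differently. We first give the applications.

\begin{proof}[Proof of Theorem \ref{liouville}]
Write $F=cL^e\prod F_i^{e_i}$, where $c\in\Z$, $e$ is odd and the $F_i$ are admissible. Then $\lambda(F)=\lambda(c)\lambda(L)\prod\lambda(F_i)^{e_i}$. By Theorem \ref{fh} below, the restriction of $\lambda$ to $[-CN,CN]$ is Gowers uniform for any fixed $C$. Choose a basis $L',L''$ of the integral linear forms with both members admissible. The condition $z\equiv z_0\bmod M$ is then a condition on $L'(z)$ together with a condition on $L''(z)$. So the claim for $\lambda$ follows from Theorem \ref{mainthm}.

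If $F$ has a repeated factor, then $\mu(F(z))=0$ outside a set of density zero. Otherwise, by the squarefree sieve \cite{Gre}, the set of $z$ such that $p^2\mid F(z)$ for some $p>Y$ has upper density tending to $0$ as $Y\to\infty$. Outside this set, $\mu(F(z))$ is $\lambda(F(z))$ times a periodic function. This gives the claim for $\mu$.
\end{proof}

A multiplicative function is \emph{aperiodic} if it has mean zero on every infinite arithmetic progression. Theorems \ref{mainthm} and \ref{fh} immediately give the following result of Elliott type.

\begin{thm}\label{elliott}
Let $a$ be a $1$-bounded aperiodic multiplicative function, let $c\in\Z$ and let $F_1,\dots,F_k$ be admissible. Then for any $1$-bounded $b_1,\dots,b_k$,
\[
\lim_{N\to\infty}\E_{m,n\le N}\,a(L(m,n)+c)\prod_{i\le k}b_i(F_i(m,n))=0.
\]
\end{thm}

Since the $b_i$ are arbitrary, this proves Chowla's conjecture for the inhomogeneous polynomials $(L+c)\prod P_i(F_i)$, where $P_1,\dots,P_k\in\Z[x]$ are any nonzero polynomials.

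Conjecture \ref{chowla} also governs the sign of the functional equation in families of elliptic curves. In the next theorem, the places of $\Q(t)$ are the closed points of $\mathbb P^1_\Q$, including $\infty$.

\begin{thm}\label{roots}
Let $\mathcal E$ be an elliptic curve over $\Q(t)$ whose places of bad reduction have degree at most $6$. Suppose that its places of multiplicative reduction have degree at most $2$ and that one of them has degree $1$. Then the root number of $\mathcal E(t)$ has mean zero as $t$ runs over $\Q$, ordered by height.
\end{thm}

\begin{proof}
Let $M_{\mathcal E}$ be the product of the irreducible binary forms defining the multiplicative places. Helfgott \cite{Hel03,Hel04} showed that if $M_{\mathcal E}$ is not constant, then the conclusion follows from two hypotheses. The first is the squarefree sieve for the forms defining the bad places, which is known in degree at most $6$ \cite{Gre}. The second is that $\lambda(M_{\mathcal E}(z))$ has mean zero on the intersection of any sector with any lattice coset. This is contained in Theorem \ref{liouville}.
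\end{proof}

An example is the family $y^2=x(x-t^2-1)(x+t)$, for which
\[
M_{\mathcal E}=mn(m^2+n^2)(m^2+mn+n^2).
\]
Our last application concerns one-variable averages and sign patterns.

\begin{thm}\label{patterns}
Let $F$ be as in Theorem \ref{liouville}.
\begin{enumerate}
\item If $F$ has a linear factor of odd multiplicity which is not a multiple of $n$, then $\E_{n\le N}|\E_{m\le N}\lambda(F(m,n))|\to0$.
\item For every $k$ and every $\epsilon\in\{\pm1\}^k$, the proportion of pairs $z,h\in\{1,\dots,N\}^2$ such that $\lambda(F(z+jh))=\epsilon_j$ for $1\le j\le k$ tends to $2^{-k}$.
\end{enumerate}
\end{thm}

\begin{proof}
In (1) the form $n$ is admissible, so the sign of the inner average may be included among the $b_i$. For (2), discard the $o(N^4)$ pairs for which some $F(z+jh)$ vanishes, and expand $\prod_j\frac12(1+\epsilon_j\lambda(F(z+jh)))$. By Theorem \ref{uniformthm}, the restriction of $\lambda\circ F$ to $[0,(k+1)N]^2$ is Gowers uniform. Lemma \ref{gvn} below, applied to the forms $z$, $h$ and $z+jh$, shows that each nonconstant term sums to $o(N^4)$.
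\end{proof}

\begin{rem}
Uniformity of every order is needed in Theorem \ref{mainthm} as $k$ grows, because $n^{2j}$ is a linear combination of the forms $(m^2+in^2)^j$ with $1\le i\le j+1$. Cubic forms cannot be admitted, because $m^3+2n^3$ is injective outside a set of density zero \cite{Hoo}. All of our cancellation comes from the linear factor. Thus we prove nothing about forms without one, such as those in \cite[Conjecture 2]{FKM}. We also obtain no rate of convergence.
\end{rem}

Here is an outline of the proof of Theorem \ref{mainthm}. Take $L=n$, and suppose that $Q=m^2+n^2$ is one of the $F_i$. Let $q$ be a product of large primes $p\equiv1\bmod4$ with $\sum_{p\mid q}1/p=T$. We write $z=gv$, where $g$ is an integer matrix of determinant $q$. For each $v$, we regard
\[
g\mapsto\prod_i b_i(F_i(gv))
\]
as a word. For a typical $z=(m,n)$, about $2T$ Gaussian primes dividing $q$ divide $m+in$. Conjugating any subset of them changes $g$ but does not change the form $Q\circ g$. So about $4^T$ matrices give each form.

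We would like the linear forms $L\circ g$ to be pairwise independent. This is false for the full set of matrices, but it essentially holds if we keep only those whose second row is primitive. These make up a proportion of about $e^{-T}$. Since $4>e$, the surviving matrices still greatly outnumber the quadratic forms they produce, and the number of words is subexponential in their length. Meanwhile, the values $f(L(gv))$ behave like independent random variables as $v$ varies, so they correlate with none of these words.

This proves cancellation only on a periodic set of small density. However, that density depends on $T$ and not on the size of the primes. We may therefore repeat the argument with many coprime moduli $q$, and the resulting independent sets cover $\Z^2$ almost evenly.

The passage from few words to orthogonality is Sarnak's argument. We carry it out as in \cite{McN}, by taking a high moment, summing over words and counting diagonal terms. The last step is a second moment argument of the kind used in \cite{Kat,BSZ}. Multiplication by primes of a quadratic ring was brought to Conjecture \ref{chowla} in \cite{FH17}. The new ingredient is Proposition \ref{fewwords}, which handles any number of quadratic rings at once.

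\subsection{Background and notation}\label{background}
We write $\E_{x\in A}$ for the average over a finite set $A$, and $\E_{n\le N}$ for the average over $1\le n\le N$. The letter $p$ always denotes a prime. Multiplicative functions are extended to even functions on $\Z$ vanishing at $0$. Points $z=(m,n)$ are treated as column vectors, and $F\circ g$ is the form $v\mapsto F(gv)$. For a vector or matrix, $|\cdot|$ is the largest absolute value of an entry. We write $X\lesssim Y$ for $|X|=O(Y)$, and all $o(1)$ terms refer to the limit $N\to\infty$ with the other parameters fixed.

We use two known results. The first is due to Green, Tao and Ziegler for $\lambda$ and $\mu$, and to Frantzikinakis and Host in general.

\begin{thm}[{\cite[Theorem 2.5]{FH17}}]\label{fh}
If $a$ is a $1$-bounded aperiodic multiplicative function and $C>0$ is fixed, then $a\cdot1_{[-CN,CN]}$ is Gowers uniform.
\end{thm}

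The second is the generalized von Neumann theorem for linear forms (see \cite[Proposition 7.1]{GT10}). In the form below, it follows from repeated use of Cauchy--Schwarz in $(\Z/N'\Z)^d$, where $N'\asymp N$ is a prime large enough to prevent wrapping around.

\begin{lem}\label{gvn}
Let $\ell_0,\dots,\ell_r$, with $r\ge1$, be pairwise linearly independent integral linear forms in two variables. Let $f_0,\dots,f_r\colon\Z^d\to\C$ be $1$-bounded and supported on $|x|\lesssim N$. If $f_0$ is Gowers uniform, then, uniformly in $f_1,\dots,f_r$,
\[
\sum_{x,y\in\Z^d}\ \prod_{i=0}^r f_i(\ell_i(x,y))=o(N^{2d}).
\]
\end{lem}

\section{Main Argument}\label{main}

This section contains the proof of Theorem \ref{mainthm}. Section \ref{section3} describes the changes needed for Theorem \ref{uniformthm}.

We begin with three reductions. First, after a change of variables in $SL_2(\Z)$, we may assume that $L$ is a multiple of $n$. Admissibility then gives $F_i(1,0)\ne0$ for every $i$.

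Second, up to a set of arbitrarily small Jordan measure, $\Omega$ is a finite disjoint union of parallelograms $\{m\in I,\ m+n\in I'\}$. The forms $m$ and $m+n$ are admissible, so the indicator function of a dilated parallelogram can be absorbed among the $b_i$. We may therefore drop $\Omega$ and assume instead that
\[
\Xi(z)=\prod_{i\le k}b_i(F_i(z))
\]
is supported on $|z|\le CN$.

Third, by rounding, we may assume that every $b_i$ takes values in a fixed finite subset $D$ of the unit disk. We round $0$ to itself, so that the support does not grow. It remains to prove
\begin{equation}\label{goal}
\sum_{z\in\Z^2}f(L(z))\Xi(z)=o(N^2).
\end{equation}
For the rest of this section, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on the forms, on $C$ and on $D$.

\subsection{Words Along Matrices of Fixed Determinant}

Let $q$ be squarefree and let $\G$ be a finite set of integer $2\times2$ matrices of determinant $q$. For $v\in\Z^2$, define
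\[
\G_v=\{g\in\G\colon gv\not\equiv0\bmod p\text{ for every }p\mid q\}
\]
and
\[
\nu(v)=\sum_{i\le k}\#\{F_i\circ g\colon g\in\G_v\}.
\]
Both depend only on $v\bmod q$, and $\E_v$ will denote the average over $(\Z/q\Z)^2$. The word $(\Xi(gv))_{g\in\G_v}$ has length $\#\G_v$, but it is determined by $\nu(v)$ elements of $D$. The next proposition makes the second number much smaller than the first.

\begin{prop}\label{fewwords}
For every $\e>0$ there is $\alpha_0>0$ with the following property. For every $P$ there are a squarefree number $q>1$, all of whose prime factors exceed $P$, and a set $\G$ of integer matrices of determinant $q$ such that:
\begin{enumerate}
\item $|g|\le5\sqrt q$ for all $g\in\G$, and the lattices $g\Z^2$ are distinct;
\item the forms $L\circ g$ for $g\in\G$, together with the two coordinate forms, are pairwise linearly independent;
\item $\E_v\,\#\G_v\ge\alpha_0q$;
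\item $\E_v\,\nu(v)\le\e\,\E_v\,\#\G_v$.
\end{enumerate}
\end{prop}

It is essential that $\alpha_0$ does not depend on $P$.

Call a prime $p$ \emph{good} if it divides none of the numbers $2F_i(1,0)$ and if, for the discriminant $\Delta$ of each quadratic $F_i$, we have $p\nmid\Delta$ and $p=x^2-\Delta y^2$ for some integers $x,y$. A prime which splits completely in the narrow ray class field of $\Q(\sqrt\Delta)$ modulo $4\Delta$ has such a representation. Applying Chebotarev's theorem to the compositum of these fields, we see that the sum of the reciprocals of the good primes diverges.

\begin{lem}\label{collisions}
Let $Q$ be one of the quadratic forms $F_i$, let $q$ be a product of distinct good primes and let $w\ge0$. Consider the forms $Q\circ g$, where $g$ is an integer matrix with $\det g=q$ and $|g|\le5\sqrt q$. The number of these forms which vanish identically modulo at least $w$ of the primes dividing $q$ is
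\[
\lesssim 2^{-w}\prod_{p\mid q}(p+1).
\]
\end{lem}

\begin{proof}
Write $Q=a_0m^2+a_1mn+a_2n^2$ and $\Delta=a_1^2-4a_0a_2$, and put
\[
J=\begin{pmatrix}a_1&2a_2\\-2a_0&-a_1\end{pmatrix}.
\]
Then $J^2=\Delta$ and $\det(Jz,z)=2Q(z)$. The matrices $\tau=x+yJ$ commute with one another, so they satisfy
\begin{equation}\label{similitude}
Q(\tau z)=(\det\tau)\,Q(z),\qquad \det\tau=x^2-\Delta y^2.
\end{equation}

For $p\mid q$, write $p=x^2-\Delta y^2$ and set $\pi_p=x+yJ$ and $\bar\pi_p=x-yJ$. The lattices $\pi_p\Z^2$ and $\bar\pi_p\Z^2$ have index $p$. They are distinct, because $\pi_p+\bar\pi_p=2x$ is prime to $p$. Hence their intersection is $p\Z^2$. By \eqref{similitude}, their reductions modulo $p$ are the two lines on which $Q$ vanishes.

Now let $g$ be as in the statement, and let $S_0$ be the set of $p\mid q$ for which $Q\circ g\equiv0\bmod p$. For $p\in S_0$, the image of $g$ modulo $p$ is one of these two lines. After exchanging $\pi_p$ and $\bar\pi_p$ if necessary, we have $g\Z^2\subset\pi_p\Z^2$. Comparing indices shows that the intersection of the lattices $\pi_p\Z^2$ for $p\in S_0$ is $(\prod_{p\in S_0}\pi_p)\Z^2$. Therefore $g=(\prod_{p\in S_0}\pi_p)h$ for an integer matrix $h$. For $S\subset S_0$, let
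\[
g_S=u_S\Big(\prod_{p\in S}\bar\pi_p\pi_p^{-1}\Big)g
=u_S\Big(\prod_{p\in S}\bar\pi_p\prod_{p\in S_0\setminus S}\pi_p\Big)h,
\]
where $u_S\in\Z[J]$ has determinant $1$ and is chosen so that $|u_S\prod_{p\in S}\bar\pi_p\pi_p^{-1}|\lesssim1$. Such a choice exists because the group of real matrices $x+yJ$ of determinant $1$ is compact modulo its subgroup with $x,y\in\Z$. This is clear for $\Delta<0$, and for $\Delta>0$ it follows from the solubility of Pell's equation.

Each $g_S$ is an integer matrix with $\det g_S=q$, $|g_S|\lesssim\sqrt q$ and $Q\circ g_S=Q\circ g$. These matrices are distinct. Indeed, if $g_S=g_{S'}$ and $p\in S\setminus S'$, then $g_S\Z^2$ lies in both $\bar\pi_p\Z^2$ and $\pi_p\Z^2$, which forces $p^2\mid q$.

So each form that we are counting arises from at least $2^w$ integer matrices of determinant $q$ and size $O(\sqrt q)$. There are $\prod_{p\mid q}(p+1)$ sublattices of index $q$ in $\Z^2$. If two of these matrices $g',g''$ have the same image lattice, then $(g')^{-1}g''$ is an integer matrix of size $O(1)$. Hence the total number of such matrices is $O(\prod_{p\mid q}(p+1))$, and the lemma follows.
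\end{proof}

\begin{proof}[Proof of Proposition \ref{fewwords}]
Let $T_0$ be large in terms of $\e$ and the forms. We may assume that $P$ is large in terms of $T_0$, $\e$ and the forms. Choose a product $q$ of distinct good primes greater than $P$ such that
\[
T=\sum_{p\mid q}\frac1p\in[T_0,T_0+1].
\]
Put $\theta=\prod_{p\mid q}(1-1/p)$, so that $e^{-2T}\le\theta\le e^{-T}$. For $j\in\Z/q\Z$, consider the lattice
\[
\Lambda_j=\{(m,n)\in\Z^2\colon m\equiv jn\bmod q\},
\]
which has index $q$. We will discard two kinds of atypical $j$.

First, we discard $j$ if $\Lambda_j$ contains a nonzero vector $(m,n)$ of size at most $U=\sqrt q/4$. Such a vector has $n\ne0$, and we may take $n>0$. Let $d=\gcd(n,q)\le U$. The congruence $m\equiv jn$ has $d$ solutions $j$ if $d\mid m$ and none otherwise. Thus each $n$ accounts for at most $d(2U/d+1)\le3U$ values of $j$, and we discard at most $3U^2=3q/16$ values in all.

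Second, let $\omega_i(j)$ be the number of $p\mid q$ which divide $F_i(j,1)$. For uniformly random $j$, these divisibility events are independent and have probability $(\deg F_i)/p$. If $F_i$ is quadratic, then Chebyshev's inequality shows that
\begin{equation}\label{typical}
\tfrac74T\le\omega_i(j)\le\tfrac94T
\end{equation}
with probability at least $1-32/T$. If $F_i$ is linear, then $\omega_i(j)\ge1$ with probability $1-\theta$. We discard $j$ if any of these conditions fails. Since $T_0$ is large, at least $q/2$ values of $j$ survive both steps.

For each surviving $j$, let $g_j$ be a matrix whose columns form a positively oriented reduced basis of $\Lambda_j$. The product of the Euclidean lengths of the columns is at most $2q/\sqrt3$, and each length exceeds $\sqrt q/4$. Hence $|g_j|\le5\sqrt q$.

The second row of $g_j$ is primitive, because $(j,1)\in\Lambda_j$. It has size at least $\sqrt q/10$, because $\det g_j=q$. If two integer matrices have the same determinant and the same primitive second row, then their first rows differ by an integer multiple of that row. For our matrices, the multiple is at most $100$ in absolute value. Allowing for signs, at most $402$ of the $g_j$ have their second row in any given direction. We keep one matrix for each direction that occurs, omitting the two coordinate directions, and call the resulting set $\G$. Then (1) and (2) hold, and $\#\G\ge q/1000$.

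Each $g\in\G$ has rank one modulo each $p\mid q$, so it belongs to $\G_v$ with probability exactly $\theta$. Therefore
\begin{equation}\label{length}
\E_v\,\#\G_v=\theta\,\#\G\ge\theta q/1000.
\end{equation}
This proves (3) with $\alpha_0=e^{-2T_0-2}/1000$.

It remains to prove (4). The image of $g_j$ modulo $p$ is the line spanned by $(j,1)$. Consequently, $F_i\circ g_j$ vanishes identically modulo $p$ if and only if $p\mid F_i(j,1)$. For every other $p\mid q$, we have
\begin{equation}\label{kernel}
g_jv\equiv0\bmod p\quad\Longleftrightarrow\quad(F_i\circ g_j)(v)\equiv0\bmod p.
\end{equation}

Suppose that $F_i$ is linear. For $g\in\G$, the form $F_i\circ g$ is nonzero, has coefficients $O(\sqrt q)$, and is divisible by some $p\mid q$. The number of such forms is $\lesssim\sum_{p>P}q/p^2\lesssim q/P$.

Suppose that $F_i$ is quadratic. By \eqref{typical} and Lemma \ref{collisions},
\[
\#\{F_i\circ g\colon g\in\G\}\lesssim2^{-7T/4}e^Tq\le e^{-T/5}q,
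\]
since $\frac74\log2>\frac65$. Fix a form $R$ in this set. If $R=F_i\circ g$ for some $g\in\G_v$, then \eqref{kernel} shows that $R(v)\not\equiv0\bmod p$ for each $p\mid q$ modulo which $R$ does not vanish identically. This necessary condition involves only $R$ and $v$. By \eqref{typical} and \eqref{kernel}, it has probability at most
\[
\theta(1-1/P)^{-9T/4}\le2\theta.
\]
Summing over $R$ and then over $i$, we obtain
\[
\E_v\,\nu(v)\lesssim\theta q\Big(e^{-T/5}+\frac1{\theta P}\Big).
\]
Together with \eqref{length} and our choices of $T_0$ and $P$, this proves (4).
\end{proof}

\subsection{The Moment Argument}

Fix $q$ and $\G$ as in Proposition \ref{fewwords}. For $r\in(\Z/q\Z)^2$, let
\[
V_r=\{v\in\Z^2\colon v\equiv r\bmod q,\ |v|\le10CN/\sqrt q\}.
\]
For large $N$ we have $\#V_r\asymp N^2/q^3$. We now show that the values $f(L(gv))$ cannot correlate with a small set of words.

\begin{lem}\label{moment}
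Fix $r$ and an integer $t\ge1$. Let $\W$ be a nonempty set of at most $e^t$ words $\epsilon=(\epsilon_g)_{g\in\G_r}$ with entries in the unit disk. Then, uniformly in $\W$,
\[
\E_{v\in V_r}\max_{\epsilon\in\W}\Big|\sum_{g\in\G_r}\epsilon_gf(L(gv))\Big|\le e\sqrt{t\,\#\G_r}+o(1).
\]
\end{lem}

\begin{proof}
Write $K=\#\G_r$. The bound is trivial if $t>K$, so assume that $t\le K$. For a fixed word $\epsilon$, expand
\[
\E_{v\in V_r}\Big|\sum_{g\in\G_r}\epsilon_gf(L(gv))\Big|^{2t}
\]
as a sum over tuples $(g_1,\dots,g_{2t})\in\G_r^{2t}$.

Suppose that some $g$ occurs exactly once in a tuple. The corresponding term is an average of $f(L(gv))$, or its conjugate, against $1$-bounded functions of the other forms $L\circ g'$. The indicator function of $V_r$ is a product of functions of the two coordinates. By Proposition \ref{fewwords}(2) and Lemma \ref{gvn}, this term is $o(1)$.

Every other tuple has at most $t$ distinct entries. There are at most $\binom Kt t^{2t}\le(eKt)^t$ such tuples, and each contributes at most $1$. So the moment is at most $(eKt)^t+o(1)$. We now apply H\"older's inequality and bound the maximum over $\W$ by a sum. The average in the statement is then at most
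\[
\big(e^t(eKt)^t+o(1)\big)^{1/(2t)}=e\sqrt{Kt}+o(1).\qedhere
\]
\end{proof}

Define
\[
A=\{gv\colon v\in\Z^2,\ g\in\G_v\}.
\]
This is the set of points of $\bigcup_{g\in\G}g\Z^2$ which are nonzero modulo every $p\mid q$, so it is periodic modulo $q$. A point $z\in A$ lies in only one lattice of index $q$, namely $\Z z+q\Z^2$. By Proposition \ref{fewwords}(1), its representation $z=gv$ is therefore unique. It follows that the density $\alpha$ of $A$ satisfies
\begin{equation}\label{density}
\alpha=\frac1q\,\E_v\,\#\G_v\ge\alpha_0.
\end{equation}

\begin{cor}\label{onA}
We have
\[
\frac1\alpha\Big|\sum_{z\in A}f(L(z))\Xi(z)\Big|\lesssim\big(\sqrt\e+o(1)\big)N^2.
\]
\end{cor}

\begin{proof}
If $\Xi(gv)\ne0$, then $|v|\le10CN/\sqrt q$, because $|g^{-1}|\le5/\sqrt q$. Hence
\begin{equation}\label{unfold}
\sum_{z\in A}f(L(z))\Xi(z)=\sum_{r\in(\Z/q\Z)^2}\ \sum_{v\in V_r}\ \sum_{g\in\G_r}f(L(gv))\Xi(gv).
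\end{equation}
Fix $r$ with $\G_r$ nonempty. For $v\in V_r$, the word $(\Xi(gv))_{g\in\G_r}$ is determined by the values $b_i(R(v))$, where $i\le k$ and $R\in\{F_i\circ g\colon g\in\G_r\}$. So at most $(\#D)^{\nu(r)}$ words occur, and Lemma \ref{moment} applies with $t\lesssim\nu(r)$. Thus \eqref{unfold} is
\[
\lesssim\frac{N^2}q\,\E_r\sqrt{\nu(r)\,\#\G_r}+o(N^2).
\]
By Cauchy--Schwarz, Proposition \ref{fewwords}(4) and \eqref{density}, the last average is at most $\sqrt\e\,\alpha q$.
\end{proof}

\subsection{Averaging Over the Modulus}

Let $\e>0$, take $\alpha_0$ from Proposition \ref{fewwords}, and choose an integer $B\ge1/(\e\alpha_0)$. Apply the proposition $B$ times, each time taking $P$ larger than all the primes already used. This produces sets $A_1,\dots,A_B$ which are periodic with pairwise coprime periods, have densities $\alpha_1,\dots,\alpha_B\ge\alpha_0$, and satisfy Corollary \ref{onA}. Put
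\[
w=\E_{j\le B}\ \alpha_j^{-1}1_{A_j}.
\]
By the Chinese remainder theorem, the functions $\alpha_j^{-1}1_{A_j}$ are independent. Each has mean $1$ and variance at most $1/\alpha_0$. Therefore
\[
\E_{|z|\le CN}|w(z)-1|^2\le\frac1{B\alpha_0}+o(1)\le\e+o(1).
\]
By Cauchy--Schwarz and Corollary \ref{onA},
\begin{align*}
\Big|\sum_zf(L(z))\Xi(z)\Big|
&\le\sum_{|z|\le CN}|w(z)-1|+\E_{j\le B}\frac1{\alpha_j}\Big|\sum_{z\in A_j}f(L(z))\Xi(z)\Big|\\
&\lesssim\big(\sqrt\e+o(1)\big)N^2.
\end{align*}
The implied constant does not depend on $\e$. This proves \eqref{goal}, and hence Theorem \ref{mainthm}.

\section{Proof of Theorem \ref{uniformthm}}\label{section3}

Let $H$ be the function in the theorem, and suppose that it is supported on $|z|\le CN$, where $C$ is an integer. Theorem \ref{mainthm} handles its $U^1$ norm. Suppose, for a contradiction, that $\|H\|_{U^s(N)}\ge\delta>0$ for some $s\ge2$ and infinitely many $N$.

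The map $\iota(m,n)=m+10CNn$ is injective on $|z|\le CN$. On that box, $z_1+z_2=z_3+z_4$ holds if and only if the same relation holds for the images. So $\iota$ matches up the cubes counted by the Gowers norms, and the function on $\Z$ obtained by transporting $H$ has $U^s(N^2)$ norm at least $\delta$. By the inverse theorem \cite[Theorem 1.3]{GTZ}, for infinitely many $N$ we have
\begin{equation}\label{correlation}
\Big|\sum_zH(z)\Psi(z)\Big|\ge\delta'N^2,\qquad\Psi(z)=\Phi(a^{\iota(z)}x\Gamma).
\end{equation}
Here $\delta'>0$ is fixed, $G/\Gamma$ is a fixed nilmanifold with $G$ connected and simply connected, and $\Phi\colon G/\Gamma\to\C$ is $1$-bounded with bounded Lipschitz constant. The function $\Phi$ and the elements $a,x\in G$ may depend on $N$. From now on, implied constants may also depend on $G/\Gamma$ and on the Lipschitz bound.

We will see that $\Psi$ has too few words to affect the argument of Section \ref{main}. The following lemma is a multiparameter version of the metric entropy bound for nilsequences used in \cite{Tao17}.

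\begin{lem}\label{nilwords}
Let $Y\ge2$ and $0<\eta<1$. There is a set of $(Y/\eta)^{O(1)}$ words with entries in the unit disk, indexed by the integer matrices $g$ with $|g|\le Y$, such that for every $v\in\Z^2$ the word $(\Psi(gv))_{|g|\le Y}$ is uniformly within $\eta$ of one of them.
\end{lem}

\begin{proof}
Choose Mal'cev coordinates
\[
(y_1,\dots,y_d)\mapsto\exp(y_1X_1)\cdots\exp(y_dX_d)
\]
on $G$ in which $\Gamma$ corresponds to $\Z^d$. For fixed $v$, the coordinates of $a^{\iota(gv)}x$ are real polynomials of bounded degree in the four entries of $g$. Right multiplication by $\exp(yX_i)$ fixes the first $i-1$ coordinates, adds $y$ to the $i$th, and changes the later ones polynomially.

For $i=1,\dots,d$ in turn, multiply on the right by $\exp(n_i(g)X_i)\in\Gamma$, where $n_i$ is the integer polynomial which moves all coefficients of the $i$th coordinate into $[0,1)$. The degrees stay bounded and the point of $G/\Gamma$ does not change. Thus the word is determined by $O(1)$ coefficients in $[0,1)$.

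For $|g|\le Y$, the coordinates are now of size $Y^{O(1)}$. Since the group law is polynomial, the map from this range of coordinates to $G/\Gamma$ has Lipschitz constant $Y^{O(1)}$. It is therefore enough to round each coefficient to a multiple of $\eta Y^{-C'}$, for a large constant $C'$.
\end{proof}

Now repeat the argument of Section \ref{main} with $\Xi\Psi$ in place of $\Xi$. The initial change of variables only replaces $\iota$ by another integral linear form, which does not affect Lemma \ref{nilwords}. The only other step that changes is Corollary \ref{onA}.

In \eqref{unfold}, replace $(\Psi(gv))_g$ by its approximation from Lemma \ref{nilwords}, with $Y=5\sqrt q$ and $\eta=\e<1$. This introduces an error $O(\e\alpha N^2)$. Lemma \ref{moment} then applies with $t\lesssim\nu(r)+\log(q/\e)$, and we obtain
\[
\frac1\alpha\Big|\sum_{z\in A}f(L(z))\Xi(z)\Psi(z)\Big|
\lesssim\Big(\sqrt\e+\sqrt{\frac{\log(q/\e)}{\alpha_0q}}+o(1)\Big)N^2.
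\]
Since $q>P$ and $\alpha_0$ is independent of $P$, the second term in parentheses is at most $\sqrt\e$ once $P$ is large. Averaging over the modulus as before gives $\sum_zH(z)\Psi(z)=o(N^2)$. This contradicts \eqref{correlation} and proves Theorem \ref{uniformthm}.

\end{document}
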